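\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}
\newcommand{\qed}{\hfill $\Box$}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pp}{\mathfrak p}
\newcommand{\PP}{\mathfrak P}
\newcommand{\ord}{{\rm ord}}
\newcommand{\Gal}{{\rm Gal}}
\title{On the distribution of the order and index of an algebraic number
modulo primes of higher degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\def\thefootnote{}
\footnote{{\it Mathematics Subject Classification (2020)}. 11N69, 11R45, 11A07, 11J81}}

\begin{abstract}
\noindent Let $g$ be an algebraic number of degree $n$ with multiplicatively
independent conjugates. We study its order and index modulo primes of residue
degree $f$. Hooley's method reaches only $f\le 2$. We show that for almost all
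$p$ the order modulo every prime above $p$ is at least $p^{f/2-o(1)}$.
If $\Q(g)$ is Galois, we deduce from the Extended Riemann Hypothesis that the order
and index of $g$ modulo $p$ have the predicted distribution over residue classes
whenever $f\le\sqrt{n/2}$. From the same hypothesis we obtain, for every $f$, explicit
algebraic numbers that are primitive roots modulo a positive proportion of the
primes of degree $f$.
\end{abstract}

\section{Introduction}
Let $g$ be a non-zero algebraic number of degree $n$ that is not a root of unity, and put
$k=\Q(g)$. Let $\pp$ be a prime ideal of $k$ at which $g$ is a unit, $p$ the rational
prime below it and $f$ its residue degree. We write $\ord_g(\pp)$ for the {\it order} of
$g$ in the multiplicative group of the residue field and $r_g(\pp)$ for the {\it index}
of the subgroup it generates, so that
$$\ord_g(\pp)\,r_g(\pp)=p^f-1.$$
The order $\ord_g(p)$ of $g$ in $(\mathcal O_k/p\mathcal O_k)^*$ is the least common multiple of
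the $\ord_g(\pp)$ with $\pp|p$. It divides the exponent $\lambda(p)$ of that group, and we
put $r_g(p)=\lambda(p)/\ord_g(p)$.

For $k=\Q$, Hooley \cite{Hooley} derived Artin's primitive root conjecture from the
Riemann Hypothesis for Dedekind zeta functions (ERH). On the same hypothesis Chinen and Murata
\cite{CM} and Moree \cite{Moree} determined how the order and the index are distributed over
residue classes. All of this has been carried over to number fields
\cite{CW,Lenstra,Ziegler,MPS}, but with the prime ideals arranged by norm, so that only
those of degree one affect the outcome.

The period of a linear recurrence modulo $p$, or the order of an integer matrix modulo $p$,
depends on all the primes above $p$. One then has to arrange the prime ideals by the size of $p$.
Roskam \cite{Roskam1} proposed a version of Artin's conjecture in this setting, and he treated
quadratic fields under ERH \cite{Roskam2} (see also \cite{CKY}). For $f\ge 3$ Hooley's
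argument breaks down. ERH controls the prime factors of the index up to about $\sqrt p$,
whereas they can be as large as $p^{\varphi(f)}$. The elementary count of primes with
small order \cite{Matthews} does not bridge the gap: for prime $f$ it gives a lower bound
for the order that is less than $p^{3/2}$, however large $f$ is. We know of no density theorem
for $f\ge3$ in the literature, and of no published example of a number that is a primitive root
modulo infinitely many primes of degree $3$.

Let $K$ be the normal closure of $k$. The group $G=\Gal(K/\Q)$ permutes the set $\Omega$ of
conjugates of $g$. For $\sigma\in G$ let $P_\sigma$ be the set of primes $p$ whose Frobenius
class contains $\sigma$, and $\pi_\sigma(x)$ its counting function. The degrees of the primes of
$k$ above $p\in P_\sigma$ are the lengths of the cycles of $\sigma$ on $\Omega$. Densities are
natural densities relative to $P_\sigma$. For $a=\sum a_jX^j\in\Z[X]$ we put
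$g^{a(\sigma)}=\prod_j(\sigma^jg)^{a_j}$.

Our first result applies to every $g$ and does not use ERH.

\begin{Thm}\label{root}
Let $\sigma\in G$, and let $\Psi\in\Z[X]$ be the monic polynomial of least degree for which
$g^{\Psi(\sigma)}$ is a root of unity. Let $\xi(p)\to\infty$. For all $p$ outside a set of
density zero, the order of $g$ modulo each prime of $K$ above $p$ with Frobenius $\sigma$ is at
least $\Psi(p)^{1/2}/\xi(p)$.

In particular, if the conjugates of $g$ are multiplicatively independent, then for almost all $p$
we have $\ord_g(\pp)\ge (N\pp)^{1/2}/\xi(p)$ for every $\pp|p$.
\end{Thm}
The order in question divides $w\Psi(p)$, where $w$ is the number of roots of unity in $K$.
So it is almost always at least about the square root of its largest possible value.

Now fix a modulus $d$. By the {\it type} of $\pp$ we mean the pair
$(r_g(\pp),\ord_g(\pp)\bmod d)$. The type of $p$, and that of a non-zero element of a finite
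field, are defined likewise. Throughout, $E$ is an arbitrary set of types. It may express, for example,
that the order or the index is congruent to $a\ ({\rm mod}\ d)$, or that the index is $1$.

For rational primes we obtain the full conjecture in a wide range.

\begin{Thm}\label{exact} {\rm (ERH)}.
Let the conjugates of $g$ be multiplicatively independent. Suppose that for every $e\ge1$ the
number of cycles of $\sigma$ with length divisible by $e$ is either $0$ or at least
$2\varphi(e)-1$. Then the primes $p\in P_\sigma$ with type in $E$ have a density $\delta_g(E)$,
and $\delta_g$ is a probability measure on the set of types. It is the predicted one:
$\delta_g(E)$ is the limit, as $z\to\infty$, of the densities given by Chebotarev's theorem
when the prime factors exceeding $z$ are deleted from the index.
\end{Thm}
For $e=1,2$ the condition is void. These are the cases that Hooley's method covers.

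\begin{Cor}\label{galois} {\rm (ERH)}.
Let $k$ be Galois and the conjugates of $g$ multiplicatively independent. Theorem \ref{exact}
applies to the primes of residue degree $f$ if $f(2\varphi(f)-1)\le n$, and so whenever
$f\le\sqrt{n/2}$. If $G$ is isomorphic to $S_m$ or $A_m$ with $m\ge4$, it applies to every
$\sigma$. In that case the sets $\{p:\ord_g(p)\equiv a\ ({\rm mod}\ d)\}$,
$\{p:r_g(p)\equiv a\ ({\rm mod}\ d)\}$ and $\{p:r_g(p)=1\}$ have the predicted densities among
all primes.
\end{Cor}

We turn to the individual prime ideals. Let $\Gamma$ be the group generated by $\Omega$. We call
$g$ {\it generic} if its conjugates are multiplicatively independent and
$\Gamma\cap K^{*\ell}=\Gamma^\ell$ for every prime $\ell$. Lemma \ref{criterion} gives a simple
test. A generic $g$ should behave like a random element of $\mathbb F_{p^f}^*$. Let $\delta(E)$
be the mean, over $p\in P_\sigma$, of the proportion of elements of $\mathbb F_{p^f}^*$ with type
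in $E$ (see Lemma \ref{model}). Put
$$B(f)=\sum_{e|f}(2\varphi(e)-1)(2\varphi(e)-2),$$
so that $B(1)=B(2)=0$, $B(3)=B(4)=6$ and $B(f)\le 4f^2-4f$.

\begin{Thm}\label{single} {\rm (ERH)}.
Let $g$ be generic, and let $\sigma$ have $c\ge1$ cycles of length $f<n$.\\
{\rm i)} Let $N_g(E)(x)$ count the $\pp$ of degree $f$, with type in $E$, that lie above primes
$p\le x$ in $P_\sigma$. Then
$$\limsup_{x\to\infty}\left|\frac{N_g(E)(x)}{c\,\pi_\sigma(x)}-\delta(E)\right|\le\frac{B(f)}{c}.$$
If $k$ is Galois, the right hand side is less than $4f^3/n$.\\
{\rm ii)} If $c\ge B(f)+2$, the primes $p\in P_\sigma$ lying below at least one $\pp$ of degree
$f$ with type in $E$ have lower density at least $\delta(E)^{B(f)+1}$. In particular, $g$ is a
primitive root modulo a positive proportion of the primes of degree $f$.
\end{Thm}

\begin{Cor}\label{examples} {\rm (ERH)}.\\
{\rm i)} Let $f\ge1$, $n\ge4f^3$ and $n\not\equiv1\ ({\rm mod}\ 3)$. For a positive proportion
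of the primes $p$, the polynomial $X^n+X+3$ has an irreducible factor of degree $f$ modulo $p$ whose
roots generate $\mathbb F_{p^f}^*$.\\
{\rm ii)} For a positive proportion of the primes $p\equiv11\ ({\rm mod}\ 35)$, the group
$\mathbb F_{p^3}^*$ is generated by $2-\zeta$ for some $\zeta$ of order $35$.
\end{Cor}

In Section \ref{explicit} some of the densities are evaluated as Euler products.

These results do not settle the general conjecture. For the inert primes of a cubic field, for
instance, they give only Theorem \ref{root}. Also, for $f\ge3$, Theorem \ref{single} confines the
upper and lower densities to an interval without showing that they coincide.

ERH has recently been proved. We use it in the form of \cite[Theorem 1.1]{Liu}, which builds on
a proof by OpenAI: the zeros of a Dedekind zeta function with $0<{\rm Re}(s)<1$ have real part
$1/2$. Granting that work, all our results are unconditional. As it is very recent, we have labelled
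the statements that depend on it. ERH enters only through Lemma \ref{middle}.

The main new tool is Proposition \ref{det}, which replaces the elementary count of primes with
small order. Its proof uses an interpolation determinant of the kind Laurent \cite{Laurent}
introduced for the six exponentials theorem, and a zero estimate of Masser \cite{Masser}. All the
primes act on one determinant, as in Gallagher's larger sieve \cite{Gallagher} and in recent work
on the largest prime factor of $a^n-b^n$ \cite{LPF}. The idea that a few large prime factors
cannot spoil many independent elements at once is due to Gupta and Murty \cite{GM}, and was refined by
Heath-Brown \cite{HB}. We apply it to the conjugates of one number, and this is why the
conclusion concerns a specified $g$.

\section{Preliminaries}
Implied constants may depend on $g$ and $d$. The letter $\ell$ denotes a prime, and $\zeta_m$ a
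primitive $m$th root of unity. We discard the finitely many $p$ that ramify in $K$ or lie below
a prime at which some conjugate of $g$ is not a unit.

\subsection{Cycles and Frobenius elements}
Fix $\sigma\in G$, of order $h$, with fixed field $F$. A {\it $\sigma$-prime} is a prime $\PP$
of $K$ with Frobenius $\sigma$. Every $p\in P_\sigma$ lies below the same number of
$\sigma$-primes, and we arrange them by the size of $p$. They correspond bijectively to the primes
of $F$ of degree one with Artin symbol $\sigma$ in $K/F$. For a $\sigma$-prime $\PP$ we have
\begin{equation}\label{frob}
\gamma^{a(\sigma)}\equiv\gamma^{a(p)}\pmod\PP\qquad(\gamma\in\Gamma,\ a\in\Z[X]).
\end{equation}
Given $\PP$, the cycles $Z$ of $\sigma$ on $\Omega$ correspond to the primes $\pp_Z$ of $k$ above
$p$: if $\tau g\in Z$, then $\pp_Z=\tau^{-1}\PP\cap k$. The degree of $\pp_Z$ is the length of
$Z$, and $\ord_g(\pp_Z)$ is the order modulo $\PP$ of any element of $Z$.

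For $Q\ge1$ put $K_Q=K(\zeta_Q,\Gamma^{1/Q})$. This field is Galois over $\Q$. Suppose $p\nmid Q$,
and let $\phi$ be the Frobenius of a prime of $K_Q$ above $\PP$. Let $Z$ have length $f$ and let
$\theta^Q\in Z$. Then $\phi^f(\theta)/\theta$ is a $Q$th root of unity that is congruent to
$\theta^{p^f-1}$. Hence, for every $t$ dividing both $Q$ and $p^f-1$,
\begin{equation}\label{symbol}
t\,|\,r_g(\pp_Z)\iff(\phi^f(\theta)/\theta)^{Q/t}=1.
\end{equation}

Besides the ordinary Chebotarev theorem we need its effective form, due to Lagarias and Odlyzko,
as stated by Serre \cite[Th\'eor\`eme 4]{Serre}. Let $L/F$ be Galois and $C$ a conjugacy class of
its group. Under ERH the number of primes of $F$ of norm at most $x$ with Frobenius class $C$ is
\begin{equation}\label{cheb}
\frac{\#C}{[L:F]}\Big({\rm Li}(x)+O\big(\sqrt x\,(\log|d_L|+[L:\Q]\log x)\big)\Big),
\end{equation}
with an absolute implied constant. Here $d_L$ is the discriminant of $L$. If $S$ is the set of
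rational primes that ramify in $L$, then by \cite[\S1]{Serre}
\begin{equation}\label{disc}
\log|d_L|\le[L:\Q]\Big(\sum_{q\in S}\log q+\#S\,\log[L:\Q]\Big).
\end{equation}

\subsection{Kummer theory for generic numbers}
\begin{Lem}\label{criterion}
Let $g$ be an algebraic integer. If some prime $q$ that is unramified in $K$ divides the norm
$N_{k/\Q}(g)$ exactly once, then $g$ is generic.
\end{Lem}
{\it Proof}. At a prime of $K$ above $q$, one conjugate of $g$ has valuation $1$ and the others
have valuation $0$. As $G$ is transitive on $\Omega$, every conjugate is singled out by some
prime above $q$. So the exponents in a product of conjugates are among the valuations of that
product. \qed

\begin{Lem}\label{kummer}
Let $g$ be generic, and let the class $b\ ({\rm mod}\ Q)$ contain a positive proportion of
$P_\sigma$. Let $Z_1,\dots,Z_m$ be distinct cycles of $\sigma$, of lengths $f_i$, and let $t_i$
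divide both $Q$ and $b^{f_i}-1$. Suppose that for each $\ell$ with $\zeta_\ell\in K$, the cycles
$Z_i$ with $\ell|t_i$ do not cover $\Omega$. Then among the $\sigma$-primes with
$p\equiv b\ ({\rm mod}\ Q)$, those with $t_i|r_g(\pp_{Z_i})$ for all $i$ have density
$1/(t_1\cdots t_m)$.
\end{Lem}
{\it Proof}. Put $H=\Gal(K_Q/K(\zeta_Q))$, and write
$\langle\kappa,\gamma\rangle=\kappa(\gamma^{1/Q})/\gamma^{1/Q}$ for $\kappa\in H$ and
$\gamma\in\Gamma$. By Chebotarev's theorem over $F$, the Frobenius elements above our $\sigma$-primes
are equidistributed in a coset $H\phi$, where $\phi$ restricts to $\sigma$ and
$\phi(\zeta_Q)=\zeta_Q^b$.

Choose $g_i\in Z_i$ and $\theta_i$ with $\theta_i^Q=g_i$. We have
$\langle\phi^j\kappa\phi^{-j},\gamma\rangle=\langle\kappa,\sigma^{-j}\gamma\rangle^{b^j}$, and
therefore
$$\frac{(\kappa\phi)^{f_i}(\theta_i)}{\theta_i}
=\frac{\phi^{f_i}(\theta_i)}{\theta_i}\,\langle\kappa,\gamma_i\rangle,
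\qquad\text{where}\quad\gamma_i=\prod_{j=0}^{f_i-1}(\sigma^{-j}g_i)^{b^j}.$$
By (\ref{symbol}) it is enough to show that
$\kappa\mapsto(\langle\kappa,\gamma_i\rangle^{Q/t_i})_i$ maps $H$ onto the product of the groups
of $t_i$th roots of unity.

If it does not, a character of some prime order $\ell$ is trivial on the image. This means that some
$\gamma=\prod_{\ell|t_i}\gamma_i^{a_i}$, with not all $a_i$ divisible by $\ell$, is an $\ell$th
power in $K(\zeta_Q)$. The exponent of $g_i$ in $\gamma$ is $a_i$. Hence
$\gamma\notin\Gamma^\ell$, and so $\gamma\notin K^{*\ell}$. Thus $K(\gamma^{1/\ell})$ is an
abelian extension of $K$ of degree $\ell$, which forces $\zeta_\ell\in K$.

Since $\Gal(K(\zeta_Q)/K)$ is central in $\Gal(K(\zeta_Q)/\Q)$, the field $K(\gamma^{1/\ell})$ is
Galois over $\Q$. By Kummer theory and genericity, $\tau\gamma\in\gamma^{\Z}\Gamma^\ell$ for all
$\tau\in G$. The conjugates occurring in $\gamma$ with exponent prime to $\ell$ therefore form a
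non-empty $G$-stable set, which must be $\Omega$. This contradicts the hypothesis. \qed

\subsection{Random elements of finite fields}
For $f=1$ the following averages were studied by Moree \cite{Moreeaverage}. Let $\nu(m;b,q)$ be
the density of the $p\in P_\sigma$ with $p^f\equiv1\ ({\rm mod}\ m)$ and
$p^f\equiv b\ ({\rm mod}\ q)$.

\begin{Lem}\label{model}
The mean $\delta(E)$ exists and is given by the absolutely convergent series
$$\delta(E)=\sum_{(t,a)\in E}\ \sum_{v=1}^\infty\frac{\mu(v)}{vt}\,\nu(vt;1+at,dt).$$
It is a probability measure on the set of types, and the types of index $1$ have positive mass.
\end{Lem}
{\it Proof}. If $t|p^f-1$, the proportion of elements of index $t$ in $\mathbb F_{p^f}^*$ is
$\sum_{vt|p^f-1}\mu(v)/(vt)$. Their order is $a$ modulo $d$ exactly when
$p^f\equiv1+at\ ({\rm mod}\ dt)$. Averaging the terms with $vt\le T$ over $p$ gives the
corresponding part of the series.

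Each $m=vt$ arises from $O_\epsilon(m^\epsilon)$ pairs, and $X^f\equiv1\ ({\rm mod}\ m)$ has
$O_\epsilon(m^\epsilon)$ solutions. So the series converges absolutely. By the Brun--Titchmarsh
inequality, the terms with $T<m\le\sqrt x$ contribute $O(T^{-1/2})$ to the average over
$p\le x$. Those with $m>\sqrt x$ contribute $O(x^{-1/4})$, by the divisor bound for $p^f-1$. This
proves the formula, and taking for $E$ the set of all types shows that the total mass is $1$.

The same estimates show that $\sum_{\ell|p^f-1}1/\ell$ is bounded on average. By Jensen's
inequality the mean of $\prod_{\ell|p^f-1}(1-1/\ell)$ is positive. \qed

\section{Primes for which the order is small}
We start with a special case of Masser's zero estimate \cite{Masser}, and include the proof.
For a subset $\Sigma$ of a group, $\Sigma(j)$ denotes the set of products of $j$ elements of
$\Sigma$.

\begin{Lem}\label{zero}
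Let $U$ be a subgroup of $(\mathbb C^*)^m$ in which every element other than $1$ has
multiplicatively independent coordinates. Let $\Sigma$ be a finite subset of $U$ containing $1$. If a
non-zero polynomial $W$ of total degree at most $T$, where $T\ge1$, vanishes on $\Sigma(m)$,
then $\#\Sigma\le T^m$.
\end{Lem}
{\it Proof}. Let $Y_j$ be the set of $y\in(\mathbb C^*)^m$ with $W(uy)=0$ for all
$u\in\Sigma(j)$. Then $Y_0\supseteq\cdots\supseteq Y_m\ni1$ and $\dim Y_0<m$. So
$\dim Y_j=\dim Y_{j+1}$ for some $j<m$. Let $V$ be an irreducible component of $Y_{j+1}$ of this
dimension. For $u\in\Sigma$ the translate $uV$ lies in $Y_j$, and hence is a component of $Y_j$.
These translates are distinct, because each element of $U$ other than $1$ generates a Zariski
dense subgroup and so cannot stabilise $V$.

On the other hand, a set defined by equations of degree at most $T$ has at most $T^m$ components.
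Indeed, by B\'ezout's theorem the sum of $T^{\dim V}\deg V$ over the components does not increase
when one more such equation is imposed. \qed\\

We call $\beta_1,\dots,\beta_s\in\Gamma$ an {\it $e$-system} if $\beta_i^{\Phi_e(\sigma)}=1$ for
all $i$, where $\Phi_e$ is the $e$th cyclotomic polynomial, and the numbers
$$\sigma^j\beta_i\qquad(1\le i\le s,\ 0\le j<\varphi(e))$$
are multiplicatively independent. These numbers then generate a group $M$ that is a free module
of rank $s$ over the domain $R=\Z[X]/(\Phi_e)$, with $X$ acting as $\sigma$.

\begin{Prop}\label{det}
Let $\beta_1,\dots,\beta_s$ be an $e$-system and $y\ge1$. Let $S(y)$ be the set of primes $p$
lying below a $\sigma$-prime modulo which $\beta_1,\dots,\beta_s$ generate a group of order at
most $y$. Then
$$\sum_{p\in S(y)}\log p\ll y^{(s+1)/(s\varphi(e))},$$
where the implied constant depends only on $K$, $\sigma$ and the system.
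\end{Prop}
{\it Proof}. Put
$$m=s\varphi(e),\qquad D=\lceil(2y)^{1/m}\rceil,\qquad N=D^m,\qquad A=(mD)^s+1,$$
so that $N\ge2y$. Write $\alpha_1,\dots,\alpha_m$ for the numbers $\sigma^j\beta_i$. For $a\in R$ let
$u(a)=(\alpha_1^a,\dots,\alpha_m^a)$. A non-zero $a$ acts injectively on $M$, so the coordinates of
$u(a)$ are then multiplicatively independent. Let $\Sigma$ consist of the $u(a)$ with
$a=\sum_{j<\varphi(e)}a_jX^j$ and $0\le a_j<A$. Then $\#\Sigma=A^{\varphi(e)}>(mD)^m$.

Consider the matrix with entries $\gamma^a$. Its rows are indexed by the $a$ with
$u(a)\in\Sigma(m)$, and its columns by the $N$ numbers
$\gamma=\alpha_1^{n_1}\cdots\alpha_m^{n_m}$ with $0\le n_i<D$. A linear relation between the
columns would give a non-zero polynomial of degree at most $mD$ that vanishes on $\Sigma(m)$. By Lemma
\ref{zero} there is none. Hence the matrix has a non-zero $N\times N$ minor $\Delta\in K$.

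Let $p\in S(y)$, and let $\PP$ be the $\sigma$-prime in question. By (\ref{frob}) the reduction of
$M$ is generated by the reductions of the $\beta_i$, so it has at most $y$ elements. Also by
(\ref{frob}), the reduction of the column indexed by $\gamma$ depends only on $\gamma$ modulo
$\PP$. There are thus at most $y$ distinct columns modulo $\PP$. On subtracting columns we find that
$$v_\PP(\Delta)\ge N-y\ge N/2.$$

Each entry is a product of powers of the $\alpha_i$ with exponents $O(AD)$. At the archimedean
places, and at the finitely many places where some $\alpha_i$ is not a unit, we therefore have
$$\log|\Delta|_v\le\log N!+O(NAD)=O(NAD).$$
At all other places $\Delta$ is integral. The product formula now gives
$$\frac N2\sum_{p\in S(y)}\log p\ll NAD.$$
Since $AD\ll D^{s+1}\ll y^{(s+1)/m}$, the result follows. \qed\\

\noindent {\tt Remark}. For $\varphi(e)=1$ the exponent is the classical $1+1/s$. In general the
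classical argument, applied to $M$, gives $1+1/(s\varphi(e))$. What matters here is that the exponent
in Proposition \ref{det} can be less than $1$.\\

\noindent {\it Proof of Theorem} \ref{root}. As $\Psi$ divides $X^h-1$, it is a product of
distinct cyclotomic polynomials. For each factor $\Phi_e$ put
$\beta_e=g^{w(\Psi/\Phi_e)(\sigma)}$. Then $\beta_e^{\Phi_e(\sigma)}=1$, and $\beta_e$ is not a
root of unity. Every non-zero element of $\Z[X]/(\Phi_e)$ divides a positive integer, so
$\beta_e$ by itself is an $e$-system.

Let $o_e$ be the order of $\beta_e$ modulo a $\sigma$-prime $\PP$. By (\ref{frob}) it divides
both $\Phi_e(p)$ and the order of $g$. The greatest common divisor of two of the numbers $\Phi_e(p)$
divides a fixed non-zero resultant. Hence the order of $g$ is $\gg\prod_eo_e$.

Let $\epsilon>0$. By Proposition \ref{det} with $s=1$, only $O(\epsilon x/\log x)$ primes in
$(x,2x]$ lie below a $\sigma$-prime with $o_e\le(\epsilon x)^{\varphi(e)/2}$. So outside a set of
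upper density $O(\epsilon)$ the order of $g$ is $\gg(\epsilon p)^{(\deg\Psi)/2}$. As $\epsilon$ is
arbitrary, this proves the first assertion.

If the conjugates are independent and $\PP$ lies above a prime $\pp$ of degree $f$, then
$\Psi=X^f-1$. Letting $\sigma$ run through $G$ gives the second assertion. \qed

\section{Large prime factors of the index}
To reach primes $\ell$ near $\sqrt x$ with (\ref{cheb}), we need a conjugacy class of bounded
size. We get one by passing to an eigenvector of $\sigma$.

\begin{Lem}\label{middle} {\rm (ERH)}.
Let $\beta$ be an $e$-system with one element, and let $\ell$ be sufficiently large. The number of
$\sigma$-primes $\PP$ with $p\le x$, $\ell|\Phi_e(p)$ and
$\beta^{\Phi_e(p)/\ell}\equiv1\ ({\rm mod}\ \PP)$ is
$$O\big({\rm Li}(x)/\ell^2+\sqrt x\log(\ell x)\big),$$
uniformly in $\ell$.
\end{Lem}
{\it Proof}. Note that $e|h$. The module $M$ generated by $\beta$ lies in a finitely generated
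group of $S$-units. So for large $\ell$ we have $M\cap K^{*\ell}=M^\ell$. We may also assume that
$\ell\nmid h$ and that $\ell$ is unramified in $K$. Then
$\Gal(K(\zeta_\ell)/F)=\langle\sigma\rangle\times(\Z/\ell\Z)^*$.

It suffices to count the $\PP$ with $p\equiv b\ ({\rm mod}\ \ell)$, where $b$ is one of the at
most $\varphi(e)$ roots of $\Phi_e$ modulo $\ell$. Write
$\Phi_e\equiv(X-b)\Theta\ ({\rm mod}\ \ell)$ with $\Theta\in\Z[X]$ monic, and put
$\gamma=\beta^{\Theta(\sigma)}$. Then $\gamma\notin M^\ell$. So $\gamma$ is not an $\ell$th power
in $K$, nor in $K(\zeta_\ell)$. Moreover $\sigma\gamma\in\gamma^bM^\ell$. It follows that
$L=K(\zeta_\ell,\gamma^{1/\ell})$ is Galois over $F$, of degree $h\ell(\ell-1)$.

The element $(\sigma,b)$ has order $h$. It raises both $\zeta_\ell$ and the class of $\gamma$ to
the power $b$. By equivariance of the Kummer pairing, its lifts to $L$ commute with
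$\Gal(L/K(\zeta_\ell))$. As $\ell\nmid h$, exactly one lift $\phi$ satisfies $\phi^h=1$. Any
conjugate of $\phi$ in $\Gal(L/F)$ is another such lift, so $\{\phi\}$ is a conjugacy class.

Let $\PP$ be one of the primes counted. Modulo $\PP$ the number $\gamma$ is a power of $\beta$,
and $\Phi_e(p)$ divides $p^h-1$. Hence $\gamma^{(p^h-1)/\ell}\equiv1\ ({\rm mod}\ \PP)$, and $\PP$
splits completely in $L$. The prime $\PP\cap F$ therefore has norm $p$ and Frobenius $\phi$.
Since $L$ ramifies only at $\ell$ and at a fixed finite set of primes, (\ref{disc}) gives
$\log|d_L|\ll[L:\Q]\log\ell$. Now apply (\ref{cheb}). \qed

\begin{Prop}\label{large} {\rm (ERH)}.
Let the conjugates of $g$ be multiplicatively independent, and let $z$ be sufficiently large. With
$$O\left(\frac{\pi(x)}z+\frac{x\log\log x}{\log^2x}\right)$$
exceptions, the primes $p\le x$ in $P_\sigma$ have the following properties.\\
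{\rm a)} Each prime $\ell>z$ other than $p$ divides $r_g(\pp)$ for at most $2\varphi(e)-2$ of the
primes $\pp|p$, where $e$ is the order of $p$ modulo $\ell$.\\
{\rm b)} For each $f$, at most $B(f)$ of the primes $\pp|p$ of degree $f$ have an index with a
prime factor exceeding $z$.
\end{Prop}
{\it Proof}. For each cycle $Z$, of length $f$ say, choose $g_Z\in Z$. For $e|f$ put
$$\beta_{Z,e}=g_Z^{a(\sigma)},\qquad\text{where}\quad a=(X^f-1)/\Phi_e.$$
The polynomials $X^ja$ with $j<\varphi(e)$ are linearly independent and have degree less than $f$.
So for fixed $e$ the $\beta_{Z,e}$ belonging to any set of distinct cycles form an $e$-system. Only
finitely many systems arise in this way.

Let $\PP$ be a $\sigma$-prime above $p$. Suppose that $\ell|r_g(\pp_Z)$, and let $e$ be the order
of $p$ modulo $\ell$. Then $e|f$ and $\ell|\Phi_e(p)$, and by (\ref{frob})
\begin{equation}\label{key}
\beta_{Z,e}^{\Phi_e(p)/\ell}\equiv g_Z^{(p^f-1)/\ell}\equiv1\pmod\PP.
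\end{equation}
Put $x_1=\sqrt x/\log^2x$ and $x_2=\sqrt x\log^{2n}x$. We discard three sets of primes $p\le x$.

First discard those for which some $r_g(\pp)$ has a prime factor in $(z,x_1]$. By (\ref{key}) and
Lemma \ref{middle} their number is $O(\pi(x)/z+x/\log^2x)$.

Next discard those for which $p^h-1$ has a prime factor in $(x_1,x_2]$. By the Brun--Titchmarsh
inequality their number is
$$\ll\frac x{\log x}\sum_{x_1<\ell\le x_2}\frac1\ell\ll\frac{x\log\log x}{\log^2x}.$$

Finally discard those for which some $\ell>x_2$ divides $r_g(\pp_Z)$ for $s=2\varphi(e)-1$
distinct cycles $Z$. By (\ref{key}) the corresponding $e$-system generates, modulo $\PP$, a group
of order at most $y=(2x)^{\varphi(e)}/x_2$. For this $s$ the exponent in Proposition \ref{det} is
$2/(2\varphi(e)-1)$. Since $\varphi(e)\le n$, the number of these primes is
$$\ll\big(x^{\varphi(e)-1/2}\log^{-2n}x\big)^{2/(2\varphi(e)-1)}\ll\frac x{\log^2x}.$$

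The remaining $p$ satisfy a), and every prime $\ell>z$ that divides one of their indices exceeds
$x_2$. If $\pp$ has degree $f$, such an $\ell$ divides $\Phi_e(p)$, where $e|f$ is the order of $p$
modulo $\ell$. For large $x$ the number $\Phi_e(p)\le(2x)^{\varphi(e)}$ has at most
$2\varphi(e)-1$ prime factors exceeding $x_2$. Together with a) this gives b). \qed

\section{Proofs of the density theorems}
We take $z>\#G$ sufficiently large and put $Q=\prod_{\ell\le z}\ell^j$. The {\it $z$-part} of an
integer is its largest divisor composed of primes $\ell\le z$. Call $p$ {\it tame} if
$\ell^j\nmid p^h-1$ for all $\ell\le z$. This is a condition on $p$ modulo $Q$, and it implies
that the $z$-part of $p^h-1$ divides $Q$. For fixed $z$ the density of the tame primes tends to
$1$ as $j\to\infty$. We always let $x$, then $j$, then $z$ tend to infinity.\\

\noindent {\it Proof of Theorem} \ref{exact}. Let $p$ have property a) of Proposition
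\ref{large}. Suppose that $\ell>z$ divides $r_g(p)$, and let $e$ be the order of $p$ modulo $\ell$.
As $\ell|\lambda(p)$, some cycle length is divisible by $e$. By hypothesis at least
$2\varphi(e)-1$ of the cycles have such a length $f$. Since $\ell\nmid f$, each of these $p^f-1$ contains
$\ell$ to the same power as $p^e-1$, and hence to the same power as $\lambda(p)$. So $\ell$ divides $r_g(\pp)$ for all
the corresponding $\pp$, contrary to a). Thus $r_g(p)$ equals its $z$-part $r'$, except for
a set of $p$ of upper density $O(1/z)$.

We claim that for tame $p$ the pair $(r',\lambda(p)/r'\bmod d)$ depends only on the Frobenius
class of $p$ in $K_{dQ}$. This class determines $p$ modulo $dQ$. By (\ref{symbol}) it also
determines the list of pairs $(\deg\pp,\gcd(r_g(\pp),Q))$ with $\pp|p$. These data give the
$z$-parts of $\lambda(p)$ and $\ord_g(p)$, and hence $r'$.

Let $\Lambda$ be the least common multiple of the polynomials $X^f-1$, with $f$ running through
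the cycle lengths. Then $\lambda(p)\,|\,\Lambda(p)\,|\,p^h-1$. A prime $\ell>z$ divides at most one of the
$\Phi_e(p)$ with $e|h$, so it does not divide $\Lambda(p)/\lambda(p)$. Therefore
$\lambda(p)/r'=\Lambda(p)/t$, where $t$ is a divisor of $Q$ determined by our data. This proves
the claim.

By Chebotarev's theorem, the tame $p$ with $(r',\lambda(p)/r'\bmod d)\in E$ have a density. They
differ from the primes with type in $E$ by a set whose upper density tends to $0$ as $j$ and then $z$ tend to infinity.
So $\delta_g(E)$ exists and is the stated limit. Outside a set of equally small upper density
$r_g(p)$ divides $Q$, and it follows that $\delta_g$ is countably additive. \qed\\

\noindent {\it Proof of Corollary} \ref{galois}. An element of order $f$ has $n/f$ cycles, all of
length $f$, and $\varphi(e)\le\varphi(f)$ for $e|f$. This gives the first assertion. An element
of $S_m$ has order $f\le3^{m/3}$, so $2f^2\le m!/2$ for $m\ge6$. For $f=2,3,4,5,6$ the values of
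$f(2\varphi(f)-1)$ are $2,9,12,35,18$, which settles $m=4$ and $m=5$. \qed\\

\noindent {\it Proof of Theorem} \ref{single}. For a prime $\pp$ of degree $f$, or an element of
$\mathbb F_{p^f}^*$, of index $r$, define the {\it truncated type} to be
$(t,(p^f-1)/t\bmod d)$, where $t=\gcd(r,Q)$. The proportion of elements of $\mathbb F_{p^f}^*$
with truncated type in $E$ depends only on the class $b$ of $p$ modulo $dQ$. Call it $\eta(b)$,
and let $\bar\eta$ be its mean over $P_\sigma$. By Lemma \ref{model}, $|\bar\eta-\delta(E)|$ is at
most the $\delta$-mass of the types whose index does not divide $Q$. Hence
$\bar\eta\to\delta(E)$.

Let $Z_1,\dots,Z_m$ be cycles of length $f$ that do not cover $\Omega$. A divisor $t$ of $p^f-1$
divides the index of a proportion $1/t$ of the elements of $\mathbb F_{p^f}^*$. So Lemma
\ref{kummer}, applied with modulus $dQ$, and M\"obius inversion show the following. Among the
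$\sigma$-primes with $p\equiv b\ ({\rm mod}\ dQ)$, those for which all of
$\pp_{Z_1},\dots,\pp_{Z_m}$ have truncated type in $E$ have density $\eta(b)^m$.

i) As $f<n$, we may take $m=1$. Summing over the $c$ cycles, we see that the $\pp$ of degree $f$
with truncated type in $E$ have limiting frequency $\bar\eta$. If $p$ is tame and has property b)
of Proposition \ref{large}, then the type and the truncated type agree for all but at most $B(f)$
of the $c$ primes of degree $f$ above $p$. Passing to the limit gives the inequality. In the Galois
case $c=n/f$.

ii) Take $m=B(f)+1$. These cycles do not cover $\Omega$, because $c>m$. By convexity, the
$\sigma$-primes for which all the $\pp_{Z_i}$ have truncated type in $E$ have density at least
$\bar\eta^m$. If $p$ is tame and has property b), at least one of these $m$ primes has its true
type in $E$. Every $p\in P_\sigma$ lies below the same number of $\sigma$-primes, so in the limit
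we obtain the lower bound $\delta(E)^m$. The assertion on primitive roots follows from the last
part of Lemma \ref{model}. \qed\\

\noindent {\it Proof of Corollary} \ref{examples}. i) The roots of $X^n+X+3$ lie outside the
closed unit disc and its constant term is prime, so it is irreducible. Modulo $3$ it equals
$X(X^{n-1}+1)$, which is separable. By Lemma \ref{criterion} its roots are generic. Osada
\cite{Osada} proved that an irreducible polynomial $X^n+aX+b\in\Z[X]$ with $(n-1)a$ and $nb$ coprime has
Galois group $S_n$, and this applies here. Since $f(B(f)+2)\le4f^3\le n$, there is a $\sigma$ with
at least $B(f)+2$ cycles of length $f$. Now apply Theorem \ref{single} ii).

ii) The number $g=2-\zeta_{35}$ has degree $24$ and norm $\Phi_{35}(2)=71\cdot122921$, which
$71$ divides exactly once. So $g$ is generic. The automorphism
$\zeta_{35}\mapsto\zeta_{35}^{11}$ has $8=B(3)+2$ cycles of length $3$, and Theorem \ref{single} ii) applies again. \qed

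\section{The densities as Euler products}\label{explicit}
In this section $G$ equals its commutator subgroup, as $A_m$ does for $m\ge5$. Then $K$ meets every
cyclotomic field in $\Q$, so $P_\sigma$ is equidistributed over the reduced residue classes
to every modulus. We put $s_\ell=\gcd(f,\ell-1)$.

\begin{Thm}\label{euler} {\rm (ERH)}.
Let $k$ be Galois and $g$ generic. Let $\sigma$ have order $f$, and suppose that
$c=n/f\ge2\varphi(f)-1$. Let $D$ be the discriminant of $\Q(\sqrt{N_{k/\Q}(g)})$. The primes
$p\in P_\sigma$ with $\ord_g(p)=p^f-1$ have density
$$\varepsilon\prod_\ell\left(1-\frac{s_\ell}{\ell^c(\ell-1)}\right)>0.$$
Here $\varepsilon=1$, unless $D$ is odd and $2s_\ell|\ell-1$ for every $\ell|D$, in which case
$$\varepsilon=1-\frac1{2^c-1}\prod_{\ell|D}\frac{-s_\ell}{\ell^c(\ell-1)-s_\ell}.$$
\end{Thm}
{\it Proof}. Here $r_g(p)$ is the greatest common divisor of the $c$ indices $r_g(\pp)$. By
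genericity the norm of $g$ is not a square, so $D\ne1$. Let $\chi_D$ be the quadratic character of
discriminant $D$. Let $z>|D|$, let $Q$ be divisible by $D$ and by all $\ell\le z$, and fix the class $b$ of
$p$ modulo $Q$. Let $t$ be a squarefree common divisor of $Q$ and $b^f-1$.

The only roots of unity in $K$ are $\pm1$. So for odd $t$, Lemma \ref{kummer} shows that
$t|r_g(p)$ with relative density $t^{-c}$. The product of the quadratic characters of $g$ modulo
the $c$ primes above $p$ is $\chi_D(b)$. Hence $r_g(p)$ is odd if $\chi_D(b)=-1$. If
$\chi_D(b)=1$, it is even as soon as $c-1$ of the indices are even. For even $t$, Lemma \ref{kummer}
therefore gives the relative density $(1+\chi_D(b))t^{-c}$.

By inclusion and exclusion, $r_g(p)$ has no prime factor $\ell\le z$ with relative density
$$\big(1-2^{-c}-2^{-c}\chi_D(b)\big)\prod_{2<\ell\le z,\ \ell|b^f-1}(1-\ell^{-c}).$$
We average this over $b$. If $D$ is even, the term containing $\chi_D$ vanishes. If $D$ is odd, we
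use that the Legendre symbols of the $s_\ell$ solutions of $b^f\equiv1\ ({\rm mod}\ \ell)$ add up
to $s_\ell$ when $2s_\ell|\ell-1$, and to $0$ otherwise. Finally we let $z\to\infty$ and apply
Theorem \ref{exact}. Each factor of the product over $\ell|D$ has absolute value at most $1/2$,
so $\varepsilon>0$. \qed\\

For $n=1$ this is Hooley's formula for a base that is not a perfect power.

The densities $\delta(E)$ of Theorem \ref{single} factor in a similar way. For a random element of
$\mathbb F_{p^f}^*$, the $\ell$-parts of the index are independent in the limit. If $\ell\nmid f$,
then $\ell^j$ divides the index with probability $s_\ell/(\ell^j\varphi(\ell^j))$. So a Dirichlet
character $\chi$, evaluated at the $\ell$-part, has mean
$$1+\frac{(\chi(\ell)-1)\,s_\ell\,\ell}{(\ell^2-\chi(\ell))(\ell-1)}.$$
For $f=1$ these are the local factors of Moree's constants $A_\chi$ \cite{Moree}.\\

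\noindent {\bf Example}. Let $f=d=3$, and let $\xi_1$ be the non-principal character modulo $3$. Then
$$A_{\xi_1}=\prod_{\ell\equiv2\,({\rm mod}\,3)}\left(1-\frac{2\ell}{(\ell^2+1)(\ell-1)}\right)
=0.17397\dots.$$
If $p\equiv2\ ({\rm mod}\ 3)$, the order and the index are congruent modulo $3$, and the mean of
$\xi_1$ at the index is $A_{\xi_1}$. These primes contribute $(1\pm A_{\xi_1})/4$ to the classes
$\pm1$. For $j\ge1$ the primes with $3^j\|p-1$ have density $3^{-j}$, and for them the order is prime to
$3$ with probability $3^{-j-1}$. They contribute $1/24$ in total. This is divided equally between the
classes $\pm1$, because $(p^3-1)/3^{j+1}$ is. The order therefore lies in the classes $0,1,2$
modulo $3$ with predicted densities
$$\frac{11}{24},\qquad\frac{13}{48}+\frac{A_{\xi_1}}4,\qquad\frac{13}{48}-\frac{A_{\xi_1}}4.$$
Now let $g$ be a generic generator of a Galois field with group $A_7$, so that $c=840$. By Theorem
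\ref{single} (ERH), the upper and lower frequencies of these classes for $\ord_g(\pp)$, over the primes
of degree $3$, lie within $1/140$ of the values above. In particular, the preference of the order for the class
$1$ over the class $2$, which Moree found for typical rational $g$, persists for these primes of degree $3$.

\end{document}
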